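\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{qu}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\FR}{FR}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\Int}{Int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Non-realizability of $\Out(F_n)$ and of mapping class groups of connected sums as homeomorphisms}
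\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Nielsen realization problem for finite index subgroups in all dimensions $d\ge 3$. Let $M$ be a connected sum of $n\ge 9d+15$ closed oriented smooth $d$-manifolds, each of which has a nontrivial finite cover. We prove that $\Homeo(M)\to\Mod(M)$ has no section over any finite index subgroup, nor over the Torelli group. In the same range, neither a finite index subgroup of $\Out(F_n)$ nor its Torelli group is realized by homeomorphisms of any compact $d$-manifold or finite $d$-complex. The proof needs no smoothness, no invariant measure and no torsion in the acting group.
\end{abstract}

\maketitle

\section{Introduction}

For a closed manifold $M$, let $p_M:\Homeo(M)\to\Mod(M):=\pi_0(\Homeo(M))$ be the projection. The Torelli group $\mathcal I(M)$ is the kernel of the action of $\Mod(M)$ on $H_*(M;\Z)$. Markovic \cite{Mar} proved that $p_M$ has no section when $M$ is a surface of large genus. His argument relies on elements of finite order, and Farb \cite[Question 6.6]{Farb} asked what happens over subgroups of finite index. Chen and Markovic \cite{CM} removed the torsion at the price of an invariant area: the Torelli group of a surface of genus at least $6$ does not lift to the area-preserving homeomorphisms. The underlying question makes sense for every manifold.

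\begin{qu}\label{q1}
For which $M$ does $p_M$ have a section over a finite index subgroup of $\Mod(M)$, or over $\mathcal I(M)$?
\end{qu}

Two obstacles appear above dimension two. The tools of \cite{Mar,CM}, namely Moore's theorem, prime ends and the Poincar\'e--Birkhoff theorem, are all planar. Characteristic classes do not help either, since making $\Homeo(M)$ discrete does not change the homology of its classifying space, by a theorem of Thurston (see \cite{McD}). The basic test case is $\#_n(S^1\times S^2)$, whose mapping class group is a finite extension of $\Out(F_n)$. Here one can also let the manifold vary.

\begin{qu}\label{q2}
Is some finite index subgroup of $\Out(F_n)$ realized by homeomorphisms of a compact manifold with fundamental group $F_n$?
\end{qu}

We settle Problem \ref{q1} for long connected sums in every dimension $d\ge3$.

\begin{thm}\label{sums}
Let $d\ge 3$ and $n\ge 9d+15$. Let $M=M_1\#\cdots\#M_n$, where each $M_i$ is a closed connected oriented smooth $d$-manifold with a connected finite cover of degree greater than one. Then $p_M$ has no section over any of the following groups: a finite index subgroup of $\Mod(M)$, the Torelli group $\mathcal I(M)$, or a term of the lower central or derived series of $\mathcal I(M)$.
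\end{thm}

Fundamental groups of closed $3$-manifolds are residually finite, by \cite{Hem} and geometrization. So the theorem applies to \emph{every closed orientable $3$-manifold with at least $42$ prime summands}.

For Problem \ref{q2} we rule out all spaces of a given dimension at once. By a \emph{space of dimension $d$} we mean a topological $d$-manifold, possibly with boundary, or a locally finite $d$-dimensional simplicial complex; it is always second countable. Let $\IA_n$ be the kernel of $\Out(F_n)\to \mathrm{GL}_n(\Z)$.

\begin{thm}\label{out}
Let $X$ be a compact connected space of dimension $d$, with an epimorphism $\pi_1(X)\to F_n$, where $n\ge 9d+15$. Let $\Lambda$ be a finite index subgroup of $\Out(F_n)$, the group $\IA_n$, or a term of the lower central or derived series of $\IA_n$. Then no action of $\Lambda$ on $X$ by homeomorphisms preserves the kernel of $\pi_1(X)\to F_n$ and induces the given outer action on $F_n$.
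\end{thm}

\begin{cor}\label{flat}
For $M$ as in Theorem \ref{sums}, there is a smooth $M$-bundle over a closed $4$-manifold which has no flat structure with holonomy in $\Homeo(M)$, even after pulling back to a finite cover of the base.
\end{cor}

All three statements follow from one theorem about free products. Let $H=H_1*\cdots*H_n$, and suppose that each $H_i$ comes with a nontrivial finite quotient $Q_i$. For $i\ne j$ and $h\in H_j$, the \emph{partial conjugation} $\alpha_{ij}(h)$ sends $x\in H_i$ to $h^{-1}xh$ and fixes the other factors. These automorphisms generate the \emph{Fouxe-Rabinovitch group} $\FR(H)<\Aut(H)$, which also acts on $Q=Q_1*\cdots*Q_n$. An action of $\Gamma<\FR(H)$ on $X$ by homeomorphisms is a \emph{realization} if $X$ has a connected regular cover with deck group $Q$ to which each $\gamma\in\Gamma$ has a lift $\hat\gamma$ satisfying $\hat\gamma(qx)=\gamma(q)\hat\gamma(x)$ for all $q\in Q$.

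\begin{thm}\label{main}
Let $\Gamma$ be a normal subgroup of $\FR(H)$ such that $\FR(H)/\Gamma$ contains no nonabelian free group. If $n\ge 9d+15$, then $\Gamma$ has no realization on a compact connected space of dimension $d$.
\end{thm}

The constant is surely not optimal. We do not know whether, for fixed large $n$, Problem \ref{q2} has a positive answer in some very high dimension. Theorem \ref{sums} does not cover surfaces, because slide maps of surfaces fail the relations of $\FR(H)$.

\para{Previous work}
Finite subgroups are realized for surfaces by Kerckhoff \cite{Ker}, and finite subgroups of $\Out(F_n)$ are realized on graphs by Culler \cite{Cul}. Morita \cite{Mor} used characteristic classes to show that finite index subgroups of surface mapping class groups of large genus do not lift to $C^2$ diffeomorphisms. That method has been carried to smooth actions in higher dimensions, for instance on K3 surfaces \cite{GKT}. For homeomorphisms of surfaces, the results of \cite{Mar,MS} use torsion, and those of \cite{CM,Chen} use area. For reducible $3$-manifolds the literature concentrates on finite groups: see Chen--Tshishiku \cite{CT}, Bregman--Tshishiku \cite{BT} and the survey \cite{Bad}. The restrictions of Bridson--Vogtmann \cite{BV} on actions of $\Aut(F_n)$ also come from finite subgroups. We know of no earlier result that excludes the finite index subgroups in Theorem \ref{out}, or those of a reducible $3$-manifold, even for diffeomorphisms. The survey \cite{MT} gives more history.

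\para{Ingredients of the paper}
The proof combines the following:
\begin{enumerate}
\item the shadowing construction of Franks \cite{Fra} for Anosov maps;
\item Markovic's idea \cite{Mar} of controlling a homeomorphism by an Anosov map that commutes with it;
\item a median argument, which plays the summands against each other;
\item a pigeonhole argument in mod $2$ homology, which replaces planar topology.
\end{enumerate}
As in \cite{CM}, we attach to a twist $g$ a region in which $g$ must move points. Here the region is recorded by a function $f$ with $f\circ g=f+1$. In a long free product we find $d+1$ independent twists whose regions have a point in common. We then show that this forces the dimension to be at least $d+1$.

\section{Independent translations and dimension}

In this section we prove the topological statement that gives the final contradiction. Homology is singular, with coefficients in $\Z/2$, and $I=[-\infty,\infty]$.

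We need two standard facts about open sets $O'\subset O$ in a space $W$ of dimension $d$. First, $H_j(O,O')=0$ for $j>d$. Second, if $(D,D')\subset(O,O')$ is a pair of compact sets, then $H_j(D,D')\to H_j(O,O')$ has finite image. To see the second fact, write $W$ as a retract of an open subset of Euclidean space by a retraction $r$. The inclusion then factors through a finite polyhedral pair lying between $(D,D')$ and $(r^{-1}O,r^{-1}O')$.

\begin{prop}\label{cube}
Let $g_1,\dots,g_k$ be homeomorphisms of a space $W$ of dimension $d$. Let $f_1,\dots,f_k:W\to I$ and $\psi:W\to[0,\infty)$ be continuous, and suppose that
\[
f_i\circ g_i=f_i+1,\qquad f_i\circ g_j=f_i\quad(i\ne j),\qquad \psi\circ g_i=\psi .
\]
Suppose that $\{\psi\le1\}$ is compact, and that at some point $x_0$ we have $\psi(x_0)=0$ and all $f_i(x_0)$ finite. Then $d\ge k$.
\end{prop}

\begin{proof}
After subtracting constants, $f_i(x_0)=0$ for all $i$. For $0\le j\le k$ put $r_j=(j+1)/(k+2)$, $F_j=(f_1,\dots,f_j):W\to I^j$, and
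\[
O_j=\{\psi<r_j,\ |f_i|<r_j \text{ for all } i>j\}.
\]
We prove the following by induction on $j$.
\begin{quote}
There are a point $b\in\R^j$ and a $j$-chain $z$ in $O_j$ such that $F_j(\partial z)$ misses $b$ and $F_j(z)$ is nonzero in $H_j(I^j,I^j- b)$.
\end{quote}
For $j=k$ this gives $H_k(O_k,O_k-F_k^{-1}(b))\ne0$, and hence $k\le d$. For $j=0$ take $z=x_0$.

Suppose that $b$ and $z$ are given for some $j<k$, and let $g=g_{j+1}$. The map $g$ preserves $F_j$, $\psi$ and the $f_i$ with $i>j+1$. So all the chains $g^{2m}z$, $m\in\Z$, lie in the compact set
\[
D=\{\psi\le r_j,\ |f_i|\le r_j\text{ for all } i>j+1\}\subset O_{j+1}.
\]
Their boundaries lie in the compact set $D'$ of points of $D$ that $F_j$ sends into the support of $\partial z$'s image under $F_j$. Note that $D'\subset O':=O_{j+1}-F_j^{-1}(b)$. Hence these chains represent only finitely many classes in $H_j(O_{j+1},O')$. There are therefore $m<m'$, a chain $w$ in $O_{j+1}$ and a chain $e$ in $O'$ with
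\[
\partial w=g^{2m}z+g^{2m'}z+e .
\]
Let $t=2m+1$. Then $f_{j+1}<t$ on $g^{2m}z$ and $f_{j+1}>t$ on $g^{2m'}z$. So $F_{j+1}(\partial w)$ lies in $\Omega=I^{j+1}-\{(b,t)\}$.

The set $\Omega$ is covered by the open set $\Omega'=(I^j-b)\times I$ and the two disjoint open sets $I^j\times[-\infty,t)$ and $I^j\times(t,\infty]$. By excision,
\[
H_j(\Omega,\Omega')\cong H_j(I^j,I^j-b)\oplus H_j(I^j,I^j-b).
\]
Both components of $F_{j+1}(\partial w)$ equal the class of $F_j(z)$, which is nonzero. Thus $F_{j+1}(\partial w)$ is nonzero in $H_j(\Omega)$, and so $F_{j+1}(w)$ is nonzero in $H_{j+1}(I^{j+1},\Omega)$. This completes the induction.
\end{proof}

\section{Free products and slide maps}

\subsection{Slide maps}
In this subsection we deduce Theorems \ref{sums} and \ref{out} and Corollary \ref{flat} from Theorem \ref{main}. We use the presentation of Fouxe-Rabinovitch \cite{FR,Gil}: the group $\FR(H)$ is generated by the $\alpha_{ij}(h)$ subject to
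\begin{enumerate}
\item[(R1)] $\alpha_{ij}(h)\alpha_{ij}(h')=\alpha_{ij}(hh')$;
\item[(R2)] $[\alpha_{ij}(h),\alpha_{kl}(h')]=1$ if $i\notin\{k,l\}$ and $k\notin\{i,j\}$;
\item[(R3)] $[\alpha_{ij}(h)\alpha_{kj}(h),\alpha_{ik}(h')]=1$ if $i,j,k$ are distinct.
\end{enumerate}
This is usually stated for freely indecomposable factors other than $\Z$. The general case follows because both groups are functorial in the factors, and $H_i$ is a retract of $H_i\times\Z$.

Let $M$ be as in Theorem \ref{sums}. Write it as the union of a sphere with $n$ open balls removed and the manifolds $M_i^\circ=M_i-(\text{open ball})$. Let $H_i$ be the fundamental group of the oriented frame bundle of $M_i^\circ$. It is finitely presented and surjects onto $\pi_1(M_i)$. The following lemma packages the usual slide maps (see \cite{McC} for $d=3$).

\begin{lem}\label{slide}
There is a homomorphism $\mu:\FR(H)\to\pi_0(\Diff(M))$ which induces the natural outer action of $\FR(H)$ on $\pi_1(M)=\pi_1(M_1)*\cdots*\pi_1(M_n)$. Its image acts trivially on $H_*(M;\Z)$.
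\end{lem}

\begin{proof}
Replace $M_i^\circ$ by a ball $B_i$. Move $B_i$ through the central region into $M_j^\circ$, around the framed loop $h$, and back the way it came. Isotopy extension gives a diffeomorphism that is the identity on $B_i$, and hence a diffeomorphism of $M$. Its isotopy class depends only on $h\in H_j$. Indeed, the central region is simply connected, and the image of $\pi_1(\mathrm{SO}(d))$ in $H_j$ is central. With the appropriate direction of travel, this class induces $\alpha_{ij}(h)$ on $\pi_1(M)$, and (R1) holds. We call it $\mu(\alpha_{ij}(h))$.

The slide is supported near the union of $\partial M_i^\circ$ and the loop. Since $d\ge3$, the two slides in (R2) can be given disjoint supports. Again since $d\ge 3$, a loop of two disjoint framed balls is determined up to homotopy by the two separate loops. So sliding $B_i$ and $B_k$ along $h$ is isotopic to sliding along $h$ a single ball that contains both. The latter map is the identity on the corresponding punctured copy of $M_i\#M_k$, which contains the support of $\mu(\alpha_{ik}(h'))$. This proves (R3).

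Finally, the collapse maps $M\to M_l$ are jointly injective on homology, and each is unchanged up to homotopy by a slide.
\end{proof}

\begin{proof}[Proof of Theorems \ref{sums} and \ref{out}]
For Theorem \ref{sums}, let $Q_i$ be a nontrivial finite quotient of $\pi_1(M_i)$, and use the homomorphism $\FR(H)\to\mathcal I(M)$ given by Lemma \ref{slide}. For Theorem \ref{out}, take $H_i=\Z$ and $Q_i=\Z/2$, and use $\FR(H)\to\IA_n$. In both cases, the preimage of any subgroup in the statement contains a normal subgroup $\Gamma$ with $\FR(H)/\Gamma$ finite or solvable. A section, or an action as in Theorem \ref{out}, would give a realization of $\Gamma$. This contradicts Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{flat}]
By (R1)--(R3), the group $\FR(H)$ is finitely presented. Over a finite presentation complex there is a smooth $M$-bundle with monodromy $\mu$: choose diffeomorphisms for the generators and isotopies for the relators. Embed the complex in $\R^5$ and pull the bundle back to the boundary of a smooth regular neighborhood. This is a closed $4$-manifold with fundamental group $\FR(H)$. A flat structure over a finite cover would realize a finite index subgroup of $\FR(H)$, and hence its normal core.
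\end{proof}

\subsection{Anosov automorphisms}
The next lemma supplies the hyperbolic elements that we need. Its proof is a computation, which we postpone to Section \ref{anosovsec}.

\begin{lem}\label{anosov}
Let $Y=H_1*H_2*H_3$, and let $\Gamma_Y$ be a normal subgroup of $\FR(Y)$ whose quotient contains no nonabelian free group. For $r=1,2,3$ there are
\begin{itemize}
\item a Euclidean space $E_r$ with an affine isometric action of $Y$ that factors through $Q_1*Q_2*Q_3$,
\item an automorphism $\varphi_r\in\Gamma_Y$ and a number $\lambda_r>1$,
\end{itemize}
with the following properties. Here $V=E_1\times E_2\times E_3$, and $\overline Y$ is the image of $Y$ in the isometry group of $V$.
\begin{enumerate}
\item Each $\varphi_r$ induces an automorphism of $\overline Y$, and $\varphi_r(y)\cdot(\lambda_rx)=\lambda_r(y\cdot x)$ for $y\in Y$ and $x\in E_r$.
\item The map $\overline Y\to V$, $y\mapsto y\cdot0$, is injective, and its image is closed and discrete.
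\item There are an index $r$ and an element $t\in Y$ such that $a=\varphi_r(t)t^{-1}$ is nontrivial in $\overline Y$. The element $t$ is a product of commutators $[h,h']$ with $h,h'$ in different factors.
\end{enumerate}
\end{lem}

\subsection{Standing notation}\label{standing}
Until the end of Section \ref{proofsec} we assume, contrary to Theorem \ref{main}, that $\Gamma$ is realized on $X$. Then $d\ge1$, since $\pi_1(X)$ is nontrivial. Merging several factors $H_i$ into one replaces $\FR(H)$ by a subgroup, and we intersect $\Gamma$ with that subgroup. We may therefore assume that
\[
n=3N,\qquad N=3k+2,\qquad k=d+1\ge2 .
\]
Group the factors in threes, so that $H=Y_1*\cdots*Y_N$. For $B\subset\{1,\dots,N\}$, let $Y_B$ be the free product of the $Y_j$ with $j\in B$.

Apply Lemma \ref{anosov} to $Y_j$ and $\Gamma\cap\FR(Y_j)$. We obtain a space $V_j$, a group $\overline Y_j$, an element $a_j\in Y_j$, and automorphisms $\varphi_{j,r}\in\Gamma$ which fix the other $Y_m$ pointwise. Choose $\delta>0$ so that, in every $V_j$, distinct points of $\overline Y_j\cdot0$ are at distance at least $\delta$.

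Let
\[
G=\overline Y_1*\cdots*\overline Y_N,
\]
which is a quotient of $Q$. We use the same letter for an element of $H$ and its image in $G$. Let $\Sigma<\FR(H)$ be the subgroup that preserves the kernel of $H\to G$. The group $\Gamma_0=\Gamma\cap\Sigma$ is normal in $\Sigma$ and contains every $\varphi_{j,r}$.

Since $Q$ has trivial center, the lifts $\hat\gamma$ are unique, so they form an action of $\Gamma$. Let $\wX$ be the intermediate cover of $X$ with deck group $G$. It is connected, and $\Gamma_0$ acts on it with
\[
\gamma(hx)=\gamma(h)\,\gamma(x),\qquad \gamma\in\Gamma_0,\ h\in G,\ x\in\wX .
\]

For $K\subset\{1,\dots,N\}$ and $c\in Y_K$, let $\iota^K_c$ be the automorphism of $H$ that is $x\mapsto cxc^{-1}$ on $Y_K$ and the identity on the other $Y_m$. These are our twists.

\begin{lem}\label{twist}
If $j\in K$, then $\iota^K_{a_j}\in\Gamma_0$.
\end{lem}

\begin{proof}
For $h$ in a factor $H_i\subset Y_K$, the automorphism $\iota^K_h$ is the product of an element of $\FR(H)$ and an inner automorphism of the single factor $H_i$. Inner automorphisms of single factors normalize $\FR(H)$, and those of different factors commute. So $\iota^K_t\in\FR(H)$ for the element $t$ of Lemma \ref{anosov}(3). Since $\Gamma$ is normal,
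\[
\iota^K_{a_j}=\varphi_{j,r}\,\iota^K_t\,\varphi_{j,r}^{-1}\,(\iota^K_t)^{-1}\in\Gamma .
\]
This automorphism acts on each $Y_m$ by a conjugation, so it lies in $\Sigma$.
\end{proof}

\section{Stations and shadowing}

\subsection{The shadowing map of a station}

\begin{defn}
A \emph{station} is a pair $v=(\sigma,j)$ with $\sigma\in\Sigma$ and $1\le j\le N$. It determines a decomposition $H=Y_v*Z_v$, where $Y_v=\sigma(Y_j)$ and $Z_v$ is the image under $\sigma$ of the free product of the other $Y_m$. The \emph{marking} of $v$ is $\sigma|_{Y_j}$. We identify stations that have the same marking and the same group $Z_v$.
\end{defn}

The group $\Sigma$ acts on stations by $\tau(\sigma,j)=(\tau\sigma,j)$. In particular, $\tau v=v$ if $\tau$ fixes $Y_v$ pointwise and preserves $Z_v$.

Let $v=(\sigma,j)$. The group $Y_v$ acts on $V_j$ through the marking. The automorphisms $\Phi_{v,r}=\sigma\varphi_{j,r}\sigma^{-1}$ lie in $\Gamma_0$. Passing to $G$, we get $G=\overline Y_v*\overline Z_v$. Define $\pi_v:G\to V_j$ by $\pi_v(h)=y\cdot0$, where $y$ is the first syllable of $h$ if that syllable lies in $\overline Y_v$, and $y=1$ otherwise. All these objects depend only on the marking and on $Z_v$.

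A subscript $r$ denotes the $E_r$-component of a map to $V_j$, and $\lambda_r$ is the corresponding number from Lemma \ref{anosov}. For $y\in Y_v$ and $h,e\in G$, normal forms give
\begin{equation}\label{pi}
\pi_v(yh)=y\cdot\pi_v(h),\qquad \pi_{v,r}(\Phi_{v,r}(h))=\lambda_r\pi_{v,r}(h),\qquad \sup_{h\in G}|\pi_v(he)-\pi_v(h)|<\infty .
\end{equation}

Fix a relatively compact set $\mathcal F\subset\wX$ that meets each $G$-orbit exactly once. Define $\kappa:\wX\to G$ by $\kappa(x)=h$ for $x\in h\mathcal F$. The map $\kappa$ is $G$-equivariant and sends compact sets to finite sets. For $\gamma\in\Gamma_0$ we have
\begin{equation}\label{kappa}
\kappa(\gamma x)\in\gamma(\kappa(x))\,\kappa(\gamma\mathcal F),
\end{equation}
and the set $\kappa(\gamma\mathcal F)$ is finite.

\begin{lem}\label{shadow}
For each station $v=(\sigma,j)$ there is a unique map $\theta_v:\wX\to V_j$ at bounded distance from $\pi_v\circ\kappa$ such that $\theta_{v,r}\circ\Phi_{v,r}=\lambda_r\theta_{v,r}$ for $r=1,2,3$. It has the following properties.
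\begin{enumerate}
\item The family of maps $\theta_v\circ h$, $h\in G$, is equicontinuous.
\item $\theta_v(yx)=y\cdot\theta_v(x)$ for $y\in Y_v$. In particular, $\theta_v$ is not constant.
\item $\theta_{\gamma v}\circ\gamma=\theta_v$ for $\gamma\in\Gamma_0$.
\item Suppose that $Z_v=Z_{v'}$, and that the marking of $v$ is the marking of $v'$ followed by $y\mapsto zyz^{-1}$ for some $z\in Z_v$. Then $\theta_v(x)=\theta_{v'}(z^{-1}x)$.
\item If $i\ne j$, then for every $x\in\wX$ we have $\theta_{(\sigma,i)}(x)=0$ or $\theta_{(\sigma,j)}(x)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $r$, and write $\Phi=\Phi_{v,r}$, $\lambda=\lambda_r$ and $\pi=\pi_{v,r}$. By \eqref{pi} and \eqref{kappa}, the function $|\pi\kappa\Phi-\lambda\pi\kappa|$ is bounded. Hence
\[
\theta_{v,r}=\lim_{m\to\infty}\lambda^{-m}\,\pi\kappa\Phi^m
\]
exists, the error of the $m$-th term is at most $C\lambda^{-m}$ for a constant $C$, and $\theta_{v,r}$ has the required properties. The difference of two solutions is bounded and is multiplied by $\lambda$ under $\Phi$, so it vanishes.

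For (1), let $\mathcal F'$ be a compact neighborhood of the closure of $\mathcal F$. Given $x$ and $m$, put $h_0=\kappa(\Phi^mx)$ and choose a neighborhood $O$ of $x$ with $\Phi^m(O)\subset h_0\mathcal F'$. For every $h\in G$ we have $\kappa\Phi^m(hO)\subset\Phi^m(h)h_0\,\kappa(\mathcal F')$. So the oscillation of $\pi\kappa\Phi^m$ on $hO$ is bounded independently of $h$ and $m$. The oscillation of $\theta_{v,r}$ on $hO$ is therefore at most a constant times $\lambda^{-m}$.

Part (2) follows from the limit formula, \eqref{pi} and Lemma \ref{anosov}(1).

Part (3) follows from uniqueness, because $\Phi_{\gamma v,r}=\gamma\Phi_{v,r}\gamma^{-1}$ and $\pi_{\gamma v}\circ\gamma=\pi_v$.

In (4), we have $\Phi_{v,r}=\Phi_{v',r}$. This automorphism fixes $z$, so it commutes with $z$ on $\wX$. Also $\pi_v(h)=\pi_{v'}(z^{-1}hz)$, which is at bounded distance from $\pi_{v'}(z^{-1}h)$. Uniqueness applies again.

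For (5), put $v=(\sigma,j)$ and $w=(\sigma,i)$. Suppose that $\theta_{v,r}(x)\ne0$ and $\theta_{w,s}(x)\ne0$. The automorphism $\Phi_{v,r}$ fixes the station $w$, so it preserves $\theta_w$ by (3). Likewise $\Phi_{w,s}$ preserves $\theta_v$. Hence both $\theta_v$ and $\theta_w$ tend to infinity along $x_m=\Phi_{v,r}^m\Phi_{w,s}^m(x)$. For large $m$, both $\pi_v(\kappa(x_m))$ and $\pi_w(\kappa(x_m))$ are then nonzero. This is impossible, since a reduced word cannot begin in both $\overline Y_v$ and $\overline Y_w$.
\end{proof}

\subsection{Shadowing is exact far from the station}
The next lemma will give the compactness required in Proposition \ref{cube}.

\begin{lem}\label{exact}
Let $v=(\sigma,j)$ be a station and let $b\in\overline Y_j\cdot0$. There is a finite set $S\subset G$ with the following property. If $|\theta_v(x)-b|\le\delta/2$, then $\pi_v(\kappa(x))=b$ or $\kappa(x)\in S$.
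\end{lem}

\begin{proof}
For each $i$, write $\theta_i=\theta_{(\sigma,i)}$ and $G_i=\sigma(\overline Y_i)$. Let $T$ be the Bass--Serre tree of $G=G_1*\cdots*G_N$. Its vertices are the elements $h\in G$ and the cosets $hG_i$, and each element is joined to the $N$ cosets that contain it.

A point $x\in\wX$ orients the edges of $T$. The edge between $h$ and $hG_i$ points toward $h$ if $\theta_i(h^{-1}x)=0$, and toward $hG_i$ otherwise. By Lemma \ref{shadow}(5), at most one edge leaves $h$. An edge leaves $hG_i$ toward $hy$ exactly when $\theta_i(h^{-1}x)=y\cdot0$, so at most one edge leaves $hG_i$. Therefore all edges point toward a single vertex or end $s(x)$ of $T$. The map $s$ is $G$-equivariant.

By Lemma \ref{shadow}(1), every point has a neighborhood on which all the maps $\theta_i\circ h^{-1}$ oscillate by less than $\delta$. If $x$ and $x'$ lie in such a neighborhood, then no coset is left by different edges for $x$ and for $x'$. So no coset lies strictly between $s(x)$ and $s(x')$. Thus $s(x)=s(x')$, or both are vertices at distance at most $2$.

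It follows that the set where $s$ is a vertex is open and closed. It is not empty: $\theta_1$ is continuous and nonconstant on the connected space $\wX$, so it takes a value outside $\overline Y_1\cdot0$, and at such a point $s(x)=G_1$. Hence $s(x)$ is always a vertex, and $s(\mathcal F)$ is bounded in $T$.

Let $T_0$ be the union of the geodesics from the vertex $1$ to the points of $s(\mathcal F)$. At a coset $hG_i$, each edge of $T_0$ that leads away from $1$ is the outgoing edge for some $x\in\mathcal F$. There are only finitely many such edges, because $\theta_i(h^{-1}\mathcal F)$ is bounded. So $T_0$ is bounded and locally finite, and hence finite.

Now let $|\theta_j(x)-b|\le\delta/2$ and $h=\kappa(x)$. The subtree $hT_0$ contains both $h$ and $s(x)$. Suppose first that it does not contain the vertex $G_j$. Then an edge leaves $G_j$ in the direction of $h$. This says that $\theta_j(x)=\pi_v(h)$, and so $\pi_v(h)=b$ by the choice of $\delta$. Suppose instead that $hT_0$ contains $G_j$. Then $h=ye$, where $y\in G_j$ and $e$ lies in a fixed finite set. By \eqref{pi}, the point $y\cdot0$ is within a fixed distance of $\theta_j(x)$, and hence of $b$. This leaves finitely many choices for $y$, and so for $h$.
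\end{proof}

\subsection{An ordering on stations}
For a station $v=(\sigma,j)$, define the disjoint closed sets
\[
L(v)=\theta_v^{-1}(0),\qquad U(v)=\theta_v^{-1}(a_j\cdot0).
\]
We think of them as the lower and the upper side of $v$. Neither is all of $\wX$.

\begin{defn}
We write $v\prec w$ if $U(v)\cup L(w)=\wX$.
\end{defn}

If $v\prec w$, then
\begin{equation}\label{nest}
L(v)\subset \wX-U(v)\subset\Int L(w).
\end{equation}
So the relation $\prec$ is transitive. By Lemma \ref{shadow}(3), it is preserved by $\Gamma_0$.

For $B\subset\{1,\dots,N\}$ and $j\notin B$, let $\beta_{B,j}\in\Sigma$ send $y\in Y_B$ to $a_j^{-1}ya_j$ and fix the other $Y_m$. We write $[B;j]$ for the station $(\beta_{B,j},j)$. Its marking is the identity of $Y_j$, and
\[
Z_{[B;j]}=Y_{P}*a_j^{-1}Y_Ba_j,
\]
where $P$ is the complement of $B\cup\{j\}$. Informally, the summands in $P$ lie below this station and those in $B$ lie above it.

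\begin{lem}\label{order}
Let $\sigma\in\Sigma$. If $j\notin B$, $B\cup\{j\}\subset B'$ and $i\notin B'$, then $\sigma[B';i]\prec\sigma[B;j]$.
\end{lem}

\begin{proof}
By transitivity we may remove the elements of $B'$ one at a time. So assume that $B'=B\cup\{j\}$. Let $\tau=\beta_{B',i}\circ\beta_{B,j}$. Since $\beta_{B,j}$ fixes the station $(\mathrm{id},i)$, we have $(\tau,i)=[B';i]$.

Let $P$ be the complement of $B\cup\{i,j\}$. The station $(\tau,j)$ has marking $y\mapsto a_i^{-1}ya_i$, and
\[
Z_{(\tau,j)}=Y_P*Y_i*a_i^{-1}a_j^{-1}Y_Ba_ja_i=Y_P*Y_i*a_j^{-1}Y_Ba_j=Z_{[B;j]} .
\]
Put $z=\sigma(a_i)$. Lemma \ref{shadow}(4) gives $\theta_{\sigma[B;j]}(x)=\theta_{(\sigma\tau,j)}(z^{-1}x)$. By Lemma \ref{shadow}(2), the point $x$ lies in $U(\sigma[B';i])$ exactly when $\theta_{(\sigma\tau,i)}(z^{-1}x)=0$. Now apply Lemma \ref{shadow}(5) at the point $z^{-1}x$.
\end{proof}

The next lemma shows that a twist moves a station strictly upward.

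\begin{lem}\label{advance}
Let $K=\{i,j,l\}$ consist of three distinct indices, and let $D$ be disjoint from $K$. Put $c=a_la_ja_i$ and $g=\iota^K_c$. Then $g\in\Gamma_0$, and
\[
[D\cup\{j,l\};i]\ \prec\ [D;l]\ \prec\ g\,[D\cup\{j,l\};i].
\]
\end{lem}

\begin{proof}
Lemma \ref{twist} gives $g\in\Gamma_0$, and Lemma \ref{order} gives the first relation.

Let $\sigma$ be $y\mapsto cyc^{-1}$ on $Y_i$ and the identity on the other $Y_m$. It is the composition of $\iota^{\{i\}}_{a_i}$ with partial conjugations of $Y_i$, so it lies in $\Sigma$. By Lemma \ref{order},
\[
\sigma[D\cup\{i\};l]\prec\sigma[D;i].
\]
It remains to identify these two stations. Let $P$ be the complement of $D\cup K$.

The first station has the identity marking on $Y_l$. Since $a_l^{-1}cY_ic^{-1}a_l=a_jY_ia_j^{-1}$, its group $Z$ is
\[
Y_P*Y_j*a_jY_ia_j^{-1}*a_l^{-1}Y_Da_l=Y_P*Y_i*Y_j*a_l^{-1}Y_Da_l .
\]
So it is $[D;l]$.

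The stations $\sigma[D;i]$ and $g[D\cup\{j,l\};i]$ both have the marking $y\mapsto cyc^{-1}$. Put $\bar a=ca_ic^{-1}$. Their groups $Z$ are, respectively,
\[
Y_P*Y_j*Y_l*\bar a^{-1}Y_D\bar a
\qquad\text{and}\qquad
Y_P*ca_i^{-1}(Y_j*Y_l)a_ic^{-1}*\bar a^{-1}Y_D\bar a .
\]
These agree, because $ca_i^{-1}=a_la_j$ lies in $Y_j*Y_l$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{proofsec}

\subsection{Outline of the proof}
We keep the notation of Section \ref{standing}. The summand $Y_1$ will stay at the bottom and $Y_N$ at the top. The remaining indices form the set $J=\{2,\dots,N-1\}$, which has $3k$ elements. Put $C=J\cup\{N\}$. For $j\in J$, consider the station
\[
w_j=[C-\{j\};j],
\]
which has only $Y_1$ below it.

We first find a point $x_0$ that is below many of the $w_j$ and not strictly below many others. We then divide $J$ into $k$ triples, each containing an index of both kinds. Each triple gives a twist $g_m$ and a function $f_m$ that is finite at $x_0$. Finally, stations at $Y_1$ and $Y_N$ cut out an invariant compact neighborhood of $x_0$. Proposition \ref{cube} then gives $d\ge k$.

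\subsection{The point $x_0$}

\begin{claim}\label{median}
There are a point $x_0\in\wX$ and a partition of $J$ into triples $K_m=\{i_m,j_m,l_m\}$, $1\le m\le k$, such that
\[
x_0\notin\Int L(w_{i_m})\quad\text{and}\quad x_0\in L(w_{j_m})\qquad\text{for all } m.
\]
\end{claim}

\begin{proof}
Let $A$ be the set of points that lie in $L(w_j)$ for at least $2k$ indices $j\in J$. Let $A'$ be the set of points that lie outside $\Int L(w_j)$ for at least $k$ indices. Both sets are closed, and they cover $\wX$ because $|J|=3k$.

By Lemma \ref{order}, $[C;1]\prec w_j\prec[\emptyset;N]$ for every $j\in J$. So any point outside $U([C;1])$ lies in $A$, and any point outside $L([\emptyset;N])$ lies in $A'$. Hence both sets are nonempty. As $\wX$ is connected, there is a point $x_0\in A\cap A'$.

Choose the $k$ indices $i_m$ using $x_0\in A'$. Since $x_0\in A$, we can choose $k$ further indices $j_m$. The remaining $k$ indices are the $l_m$.
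\end{proof}

Put $D_m=C-K_m$. Lemma \ref{order} gives $w_{j_m}\prec[D_m;l_m]$, and therefore
\begin{equation}\label{below}
x_0\in L([D_m;l_m])\qquad\text{for all } m.
\end{equation}

\subsection{The translation functions}
Let $g_m\in\Gamma_0$ be the twist that Lemma \ref{advance} associates to $(i_m,j_m,l_m)$. The $g_m$ commute, because the triples are disjoint.

\begin{claim}\label{functions}
There are continuous functions $f_m:\wX\to[-\infty,\infty]$, finite at $x_0$, such that $f_m\circ g_m=f_m+1$ and $f_m\circ g_{m'}=f_m$ for $m'\ne m$.
\end{claim}

\begin{proof}
Fix $m$, and write $i=i_m$, $g=g_m$ and $w=w_i$. By Lemma \ref{advance},
\[
w\prec[D_m;l_m]\prec gw,
\]
so $g^sw\prec g^{s+1}w$ for all $s\in\Z$. Define continuous functions $\wX\to[0,1]$ by
\[
u=\frac{|\theta_w|}{|\theta_w|+|\theta_w-a_i\cdot0|},\qquad u_s=u\circ g^{-s}.
\]
By Lemma \ref{shadow}(3), $u_s$ equals $0$ exactly on $L(g^sw)$ and equals $1$ exactly on $U(g^sw)$. Thus $u_s(x)<1$ implies $u_{s+1}(x)=0$. Put
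\[
f_m=\sum_{s\ge0}u_s-\sum_{s<0}(1-u_s).
\]
At each point at least one of the two sums vanishes. The truncation of $f_m$ to $[-R,R]$, for an integer $R>0$, is given by the terms with $-R\le s<R$. So $f_m$ is continuous. Since $u_s\circ g=u_{s-1}$, we have $f_m\circ g=f_m+1$.

Let $m'\ne m$. The twist $g_{m'}$ fixes $Y_i$ pointwise. It preserves $Z_w=Y_1*a_i^{-1}Y_{C-\{i\}}a_i$, because $K_{m'}\subset C-\{i\}$. So it fixes the station $w$ and preserves $u$. As it commutes with $g$, it preserves $f_m$.

By \eqref{below} and \eqref{nest}, $x_0\in L(gw)$, so $u_1(x_0)=0$. Since $g^{-1}w\prec w$ and $x_0\notin\Int L(w)$, \eqref{nest} gives $u_{-1}(x_0)=1$. Hence $0\le f_m(x_0)\le1$.
\end{proof}

\subsection{Finishing the proof}

\begin{claim}\label{compact}
There is a continuous function $\psi:\wX\to[0,\infty)$, invariant under every $g_m$, such that $\psi(x_0)=0$ and $\{\psi\le1\}$ is compact.
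\end{claim}

\begin{proof}
Consider the following $k+2$ stations $v$, each with a target point $b_v$:
\[
[C;1]\ \text{ with target } a_1\cdot0,\qquad [\emptyset;N]\ \text{ and }\ [K_m;N]\ \ (1\le m\le k)\ \text{ with target } 0 .
\]
Define $\psi=\frac2\delta\max_v|\theta_v-b_v|$.

For each of these stations, every triple lies entirely above it or entirely below it. So every $g_m$ fixes all of them, and $\psi$ is invariant.

Since $[C;1]\prec w_{i_1}$ and $x_0\notin\Int L(w_{i_1})$, we have $x_0\in U([C;1])$. Given $m$, choose $m'\ne m$, which is possible because $k\ge2$. Then $K_m\cup\{N\}\subset D_{m'}$. By Lemma \ref{order}, the station $[D_{m'};l_{m'}]$ precedes both $[K_m;N]$ and $[\emptyset;N]$. By \eqref{below}, $x_0$ lies on the lower side of both. Hence $\psi(x_0)=0$.

For compactness, we check that every $h\in G-\{1,a_1\}$ has $\pi_v(h)\ne b_v$ for one of these stations. Let $y$ be the first syllable of $h$ in $G=\overline Y_1*\cdots*\overline Y_N$. Recall that $\pi_{[B;j]}(h)$ is read from the first syllable of $\beta_{B,j}^{-1}(h)$, and that $\beta_{B,j}^{-1}$ sends $z\in Y_B$ to $a_jza_j^{-1}$.
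\begin{itemize}
\item If $y\in\overline Y_N$, then $\pi_{[\emptyset;N]}(h)=y\cdot0\ne0$.
\item If $y\in\overline Y_j$ with $j\in K_m$, then $\pi_{[K_m;N]}(h)=a_N\cdot0\ne0$.
\item If $y\in\overline Y_1$, then $\pi_{[C;1]}(h)$ is $ya_1\cdot0$ when $h\ne y$, and $y\cdot0$ when $h=y$. This differs from $a_1\cdot0$ unless $h=a_1$.
\end{itemize}
By Lemma \ref{exact}, the map $\kappa$ therefore takes only finitely many values on the closed set $\{\psi\le1\}$. So this set is compact.
\end{proof}

The cover $\wX$ is a space of dimension $d$. By Claims \ref{functions} and \ref{compact}, the homeomorphisms $g_1,\dots,g_k$ satisfy the hypotheses of Proposition \ref{cube}. Hence $d\ge k=d+1$. This contradiction proves Theorem \ref{main}.\qed

\section{Anosov analysis and proof of Lemma \ref{anosov}}\label{anosovsec}

When $Q_1=Q_2=Q_3=\Z/2$, the construction below is a version of the familiar action of the pure braid group on three strands on a torus, that is, of the Burau representation at $-1$.

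\subsection{A family of affine actions}
Let $F=Q_1\times Q_2\times Q_3$, and let $\rho:Y\to F$ be the natural map. The element
\[
e=\prod_{i=1}^3\Big(1-\frac1{|Q_i|}\sum_{q\in Q_i}q\Big)\in\R[F]
\]
is a nonzero central idempotent with rational coefficients. The group $F$ acts orthogonally on $E=\R[F]e$ by left multiplication, and $\sum_{q\in Q_i}q$ acts as zero for each $i$.

For $\xi=(\xi_1,\xi_2,\xi_3)\in\R^3$, define an isometric action $\cdot_\xi$ of $Y$ on $E$ by
\[
h\cdot_\xi x=\xi_ie+\rho(h)(x-\xi_ie),\qquad h\in H_i .
\]
It factors through $Q_1*Q_2*Q_3$. We have $y\cdot_\xi x=z_\xi(y)+\rho(y)x$, where $z_\xi(y)$ is linear in $\xi$ and lies in the lattice $\Z[F]e$ when $\xi\in\Z^3$.

Let $h_2\in H_2$ and $h_3\in H_3$ have images $q_2$ and $q_3$. The commutator $h_2h_3h_2^{-1}h_3^{-1}$ acts as the translation by
\[
h_2h_3\cdot_\xi0-h_3h_2\cdot_\xi0=(\xi_2-\xi_3)(1-q_2)(1-q_3)e .
\]
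Let $t_{23}$ be a product of such commutators, one for each pair $(q_2,q_3)\in Q_2\times Q_3$. It acts as the translation by $m_1(\xi_2-\xi_3)e$, where $m_1=|Q_2||Q_3|\ge4$. In the same way we obtain $t_{13}$, which acts as the translation by $m_2(\xi_1-\xi_3)e$, where $m_2=|Q_1||Q_3|\ge4$.

Let $u\in\FR(Y)$ send $h\in H_1$ to $t_{23}ht_{23}^{-1}$ and fix $H_2$ and $H_3$. Let $v\in\FR(Y)$ send $h\in H_2$ to $t_{13}ht_{13}^{-1}$ and fix $H_1$ and $H_3$. Conjugating by a translation moves the fixed point of a factor and keeps its linear part. So $u(y)\cdot_\xi x=y\cdot_{u^*\xi}x$ and $v(y)\cdot_\xi x=y\cdot_{v^*\xi}x$, where
\[
u^*\xi=(\xi_1+m_1(\xi_2-\xi_3),\ \xi_2,\ \xi_3),\qquad v^*\xi=(\xi_1,\ \xi_2+m_2(\xi_1-\xi_3),\ \xi_3).
\]
Every word $\varphi$ in $u$ and $v$ thus gives an invertible linear map $\varphi^*$ of $\R^3$ with $\varphi(y)\cdot_\xi x=y\cdot_{\varphi^*\xi}x$. It preserves the plane $\{\xi_3=0\}$ and has determinant one there.

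\subsection{Choosing the automorphisms}

\begin{claim}
Let $\varphi=u^{k_1}v^{l_1}\cdots u^{k_s}v^{l_s}$, with $s\ge1$ and all exponents nonzero. Then $\varphi^*$ has no eigenvalue of modulus one on the plane $\{\xi_3=0\}$.
\end{claim}

\begin{proof}
Suppose that a complex eigenvector has an eigenvalue of modulus one. Apply the syllables of $\varphi^*$ to it one at a time, periodically in both directions. They change the two coordinates alternately. This produces a nonzero sequence $(x_i)_{i\in\Z}$ such that $|x_i|$ is periodic and
\[
x_{i+1}=x_{i-1}+c_ix_i,\qquad |c_i|\ge4 .
\]
At a maximum of $|x_i|$ we get $4|x_i|\le2|x_i|$, which is absurd.
\end{proof}

\begin{proof}[Proof of Lemma \ref{anosov}]
By the claim, $u$ and $v$ generate a free group of rank two. By hypothesis, $\Gamma_Y$ meets this group in a nontrivial normal subgroup. So $\Gamma_Y$ contains a word $\varphi$ of the form in the claim. After replacing $\varphi$ by its square, $\varphi^*$ has eigenvalues $\lambda>1$ and $\lambda^{-1}$ on the plane $\{\xi_3=0\}$. Let $\xi^{(1)}$ and $\xi^{(2)}$ be the corresponding eigenvectors, and put $\varphi_1=\varphi$ and $\varphi_2=\varphi^{-1}$.

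Exchanging the roles of $H_2$ and $H_3$ gives an element $\varphi'\in\Gamma_Y$ with two such eigenvectors spanning $\{\xi_2=0\}$. One of them, say $\xi^{(3)}$, lies outside $\{\xi_3=0\}$. Let $\varphi_3$ be whichever of $\varphi'^{\,\pm1}$ expands it. Then $\xi^{(1)},\xi^{(2)},\xi^{(3)}$ form a basis of $\R^3$, and $\varphi_r^*\xi^{(r)}=\lambda_r\xi^{(r)}$ with $\lambda_r>1$.

Let $E_r$ be $E$ with the action $\cdot_\xi$ for $\xi=\xi^{(r)}$. The identity in (1) holds because
\[
\varphi_r(y)\cdot_\xi(\lambda_rx)=y\cdot_{\lambda_r\xi}(\lambda_rx)=\lambda_r(y\cdot_\xi x).
\]

An element $y$ fixes $0\in V$ exactly when $z_\xi(y)=0$ for all $\xi\in\R^3$. For $\xi=(1,1,1)$ this gives $\rho(y)e=e$. Since $e$ is central, $\rho(y)$ then acts trivially on $E$, so $y$ acts trivially on $V$. Thus the orbit map of $\overline Y$ is injective, and the kernel of $Y\to\overline Y$ is
\[
\{y: z_\xi(y)=0\text{ for all }\xi\}.
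\]
This kernel is preserved by each $\varphi_r$, because $z_\xi(\varphi_r(y))=z_{\varphi_r^*\xi}(y)$. This completes (1). After changing from the basis $\xi^{(r)}$ to the standard basis of $\R^3$, the orbit of $0$ lies in the lattice $(\Z[F]e)^3$. This proves (2).

For (3), take $t=t_{23}$. Choose $r$ so that the second and third coordinates of $\xi^{(r)}$ differ. Then $t$ acts on $E_r$ as a nonzero translation, and $\varphi_r(t)$ acts as $\lambda_r$ times that translation. Hence $\varphi_r(t)t^{-1}$ acts nontrivially.
\end{proof}

\end{document}
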